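# Unconditional uniqueness and classification of multi-solitons for the nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the focusing energy-subcritical NLS with power $p>2$ ($p>5/2$ in dimension one). We prove that every solution converging in $H^1$ to a sum of ground-state solitons with distinct velocities converges exponentially. Such a solution is unique in the mass-subcritical and mass-critical cases. In the mass-supercritical case these solutions form exactly an $N$-parameter family, where $N$ is the number of solitons. We assume no rate of convergence, no lower bound on the relative speeds, and no spectral condition.

## 1. Introduction

Consider
$$i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad x\in\mathbb R^d. \tag{1}$$
Let $Q_\omega$ be the positive radial $H^1$ solution of $-\Delta Q+\omega Q=Q^p$. Fix $N\ge2$, frequencies $\omega_k>0$, phases $\gamma_k^0$, positions $y_k^0$ and distinct velocities $v_k$. Put
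$$R_k=e^{i(v_k\cdot x/2-|v_k|^2t/4+\omega_kt+\gamma_k^0)}Q_{\omega_k}(x-v_kt-y_k^0),\qquad R=\sum_{k=1}^NR_k .$$
A *multi-soliton* is a solution $u\in C([T,\infty);H^1)$ of (1) with
$$\lim_{t\to\infty}\|u(t)-R(t)\|_{H^1}=0 .$$
We identify solutions that agree for large $t$.

### Previous results

Multi-solitons were constructed by Merle [Me], Martel–Merle [MM1] and Côte–Martel–Merle [CMM]. Their uniqueness was left open in [MM1] and raised again in Martel's ICM address [Ma2]. The best known results are the following.

* Le Coz, Li and Tsai [LLT] proved uniqueness for large relative speeds, in a class of exponentially convergent solutions.
* Côte and Friederich [CF] proved uniqueness for $d\le2$ and $3\le p\le1+4/d$, assuming $\|u-R\|_{H^1}=O(t^{-n})$ with $n$ large. They describe the unconditional statement as out of reach.
* For $p=1+4/d$ and $d\le2$, Cao, Su and Zhang [CSZ] lowered the rate to $t^{-2-}$ in $H^1$, or to $t^{-1/2-}$ in a weighted space. They need nearly equal frequencies or large relative speeds.
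* For $d=1$ and $p>5$, Combet [Co2] constructed an $N$-parameter family and left the classification open.

Unconditional results are known for generalized KdV [Ma1, Co1] and for a Klein–Gordon equation [CJ]. See [MM2, Remark 1.1] for a recent account.

### The result

We assume throughout that
$$d\ge2,\quad 2<p<1+\frac4{d-2},\qquad\text{or}\qquad d=1,\quad p>\frac52, \tag{2}$$
with no upper bound when $d=2$. This forces $d\le5$.

**Theorem.** *Assume (2).*

1. *There is $c>0$ such that every multi-soliton satisfies $\|u(t)-R(t)\|_{H^1}=O(e^{-ct})$.*
2. *If $p\le1+4/d$, there is exactly one multi-soliton.*
3. *If $p>1+4/d$, there are $n,T_0$ with the following property. For $T\ge T_0$ and $H\in\mathbb R^N$ with $|H|\le T^{-n-7}$, there is a multi-soliton $u_{T,H}$ on $[T,\infty)$. The map $H\mapsto u_{T,H}(T)\in H^1$ is a bi-Lipschitz embedding. Every multi-soliton equals $u_{T,H}$, for each sufficiently large $T$ and exactly one $H$.*

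This covers the cubic equation in dimensions 1, 2 and 3. The remaining powers, $p\le2$ (or $p\le5/2$ if $d=1$), are not treated.

### Method

We follow Schlag's construction of stable manifolds [S]. He splits the linearized flow into root, hyperbolic and dispersive parts, controls the last part by Kato smoothing and dispersive estimates for the matrix operator, and closes with a Lyapunov–Perron contraction. We use this scheme to build a stable manifold of $R$ at $t=\infty$ (Section 7). The main task is to show that every multi-soliton lies on it. This takes two new steps.

First, a virial correction makes a combination of the soliton phases almost monotone. The phases converge, so $\int^\infty\|u-\tilde R\|_{H^1}^2dt<\infty$, where $\tilde R$ is a modulated version of $R$ (Section 4).

Second, we use an almost conserved "particle number" whose quadratic form, unlike the energy, is the same far from every soliton. Its cubic errors are removed by smoothing estimates for the radiation and by a normal form for everything else. Internal modes and threshold resonances therefore need not be excluded (Section 5). The critical case has a different ending (Section 6).

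## 2. The linearized operator

We regard $L^2$ as a real Hilbert space, with $\langle g,h\rangle=\operatorname{Re}\int g\bar h$ and norm $\|\cdot\|$. Set $F(u)=|u|^{p+1}/(p+1)$ and
$$M(u)=\tfrac12\|u\|^2,\qquad \mathsf P(u)=\tfrac12\langle-i\nabla u,u\rangle,\qquad E(u)=\tfrac12\|\nabla u\|^2-\int F(u).$$
A pair $(q,r)$ is admissible if $2/q+d/r=d/2$, $q\ge2$ and $2\le r<\infty$. We use the $H^1$ Cauchy theory and the free Strichartz and local smoothing estimates [Ca, KT, KPV]. The words critical, subcritical and supercritical refer to $p=1+4/d$.

Fix $\omega$ and write
$$Q=Q_\omega,\quad V=f'(Q),\quad L=-\Delta+\omega-V,\quad A=-iL,\quad A_0=-i(-\Delta+\omega).$$
Here $V$ is real-linear and symmetric. Let $\Lambda=\frac2{p-1}+x\cdot\nabla$, so that $\partial_\omega Q=\Lambda Q/2\omega$. Then
$$L(iQ)=0,\qquad L\nabla Q=0,\qquad L\Lambda Q=-2\omega Q,\qquad L(ixQ)=-2i\nabla Q .$$
The number $\kappa=\langle Q,\Lambda Q\rangle$ vanishes exactly in the critical case.

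We recall some standard facts [W, DR, CMM]. In the critical case $L(i|x|^2Q)=-4i\Lambda Q$, and there is a real radial $\rho$ with $L\rho=|x|^2Q$ and $\langle\rho,Q\rangle\ne0$. In the supercritical case there are $e>0$ and $Y^\pm$ with $AY^\pm=\pm eY^\pm$ and $\langle Y^-,iY^+\rangle=1$. All these functions are smooth and decay exponentially with their derivatives. Each derivative of $Q$ is $O(Q)$. Moreover,
$$\langle Lg,g\rangle\ge c\|g\|_{H^1}^2-C\sum_{Z\in\mathcal Z}\langle g,Z\rangle^2, \tag{3}$$
where
$$\mathcal Z=\begin{cases}\{x_jQ,\ i\Lambda Q,\ Q\}&\text{(subcritical)},\\ \{x_jQ,\ i\rho,\ |x|^2Q,\ Q\}&\text{(critical)},\\ \{x_jQ,\ i\Lambda Q,\ iY^\pm\}&\text{(supercritical)}.\end{cases}$$
The noncritical versions are often stated with $\partial_jQ,iQ$ in place of $x_jQ,i\Lambda Q$. One passes between the two by adding to $g$ an element of $\ker L$.

Let $X_0$ be the span of $iQ,\partial_jQ,\Lambda Q,ix_jQ$, together with $i|x|^2Q,\rho$ in the critical case and $Y^\pm$ in the supercritical case. It is $A$-invariant, and the symplectic form $\langle i\cdot,\cdot\rangle$ is nondegenerate on it. Let $P$ be the projection onto $(iX_0)^\perp$ along $X_0$. It commutes with $A$.

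Since $\mathcal Z\subset iX_0$, the form $\langle L\cdot,\cdot\rangle$ is an equivalent inner product on $PH^1$. The group $e^{tA}$ preserves it, so $A$ is skew-adjoint there. By the Fredholm alternative, $A:PH^{s+2}\to PH^s$ is an isomorphism. Thus $|A|\ge c>0$, and the spectrum of $|A|$ below $\omega$ is discrete. Conjugating by powers of $A$ and interpolating, we see that a bounded Borel function $m(|A|)$ has norm $\lesssim_s\sup|m|$ on $PH^s$.

Put $\theta=\min(1,p-2)$ and $w=e^{-c_0\langle x\rangle}$. Here $c_0>0$ is small, and in particular $Q^\theta\lesssim w^3$.

**Lemma 1.** *The operator $B=L|A|^{-1}P$ is bounded and symmetric on $L^2$. It satisfies $\langle Bg,g\rangle\simeq\|Pg\|^2$, and $\langle Bg,Ag\rangle=0$ for $g\in H^1$. With $K=B-I$, the operator $w^{-1}K:L^2\to H^1$ is bounded.*

A localization property of this kind appears in [BS].

*Proof.* The first assertions follow from the spectral theorem and interpolation between $PH^1$ and $PH^{-1}$. The spectral theorem also gives
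$$B=\frac i\pi\,\mathrm{p.v.}\!\int_{\mathbb R}(\tau-A)^{-1}P\,d\tau,\qquad I=\frac i\pi\,\mathrm{p.v.}\!\int_{\mathbb R}(\tau-A_0)^{-1}d\tau .$$
By the resolvent identity,
$$K=P-I+\frac i\pi\int_{\mathbb R}(\tau-A_0)^{-1}\,iV\,(\tau-A)^{-1}P\,d\tau .$$
We have $\|(\tau-A)^{-1}P\|_{L^2\to L^2}\lesssim\langle\tau\rangle^{-1}$. For small $b\in\mathbb R^d$,
$$|(\xi+ib)^2+\omega-i\tau|\gtrsim1+|\xi|^2+|\tau|.$$
Hence $(\tau-A_0)^{-1}:wL^2\to wH^1$ has norm $\lesssim\langle\tau\rangle^{-1/2}$, and the integral converges in the required norm. ∎

Let $P_c$ be $P$ minus the spectral projection onto all eigenvectors of $|A|$. Let $\psi$ be smooth and real, zero on $[0,\omega+\delta]$ for some $\delta>0$, and equal to 1 near infinity. Put $\Psi=\psi(|A|)P_c$. For an admissible pair with $q>2$, define the space-time spaces
$$\mathcal Y^s=L^\infty H^s\cap L^qW^{s,r}\cap w^{-1}L^2H^{s+1/2},\qquad \mathcal F^s=L^1H^s+L^{q'}W^{s,r'}+wL^2H^{s-1/2}.$$

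**Lemma 2.** *Let $|s|\le1$. If $\partial_t\phi=A\phi+\Psi h$ and $\phi(T)=\Psi g$, then*
$$\|\phi\|_{\mathcal Y^s}\lesssim_\psi\|g\|_{H^s}+\|h\|_{\mathcal F^s}$$
*on any interval starting at $T$.*

*Proof.* We use the method of [S, Sections 7–8] and [RS]. For the treatment of embedded eigenvalues, compare [CPV].

*Step 1: the resolvent.* The complexification of $A$ is $-i\mathcal H$, where
$$\mathcal H=\mathcal H_0+\mathcal V,\qquad \mathcal H_0=\operatorname{diag}(-\Delta+\omega,\ \Delta-\omega).$$
Write $\mathcal R(z),\mathcal R_0(z)$ for the resolvents. By symmetry, consider $\operatorname{Re}z\ge\omega+\delta$ and $0<\operatorname{Im}z\le1$. The free limiting absorption principle [A] says that $w\mathcal R_0w$ is $O(|z|^{-1/2})$ on $H^\sigma$ and $O(1)$ from $H^\sigma$ to $H^{\sigma+1}$. Since $w$ decays exponentially, the explicit kernel shows that $w\mathcal R_0w$ continues analytically across $(\omega,\infty)$. We have
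$$w\mathcal Rw=(I+w\mathcal R_0w\cdot w^{-2}\mathcal V)^{-1}\,w\mathcal R_0w .$$
For large $|z|$ this is uniformly bounded from $H^{s-1/2}$ to $H^{s+1/2}$. By the analytic Fredholm theorem it is meromorphic near $[\omega+\delta,\infty)$. It has finitely many poles on this half-line, with principal parts of finite rank.

On the range of $P$, the operator $\mathcal H$ is self-adjoint for the energy product. So the real poles are simple and are exactly the eigenvalues. The residues are $-wE_\lambda w$, where $E_\lambda$ is the eigenprojection. Let $E_*$ be the sum of the $E_\lambda$ with $|\lambda|\ge\omega+\delta$. Then $E_*$ has finite rank, and $w\mathcal R(z)(P-E_*)w$ is uniformly bounded for $|\operatorname{Re}z|\ge\omega+\delta$.

Extend $\psi$ evenly. For $0<|\operatorname{Im}z|\le1$,
$$\mathcal R(z)\Psi=\psi(\operatorname{Re}z)\,\mathcal R(z)(P-E_*)+\frac{\psi(\mathcal H)-\psi(\operatorname{Re}z)}{\mathcal H-z}(P-E_*).$$
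The last spectral multiplier is $O(\langle\lambda\rangle^{-1})$, uniformly in $z$. Hence $w\mathcal R(z)\Psi w:H^{s-1/2}\to H^{s+1/2}$ is uniformly bounded. By Plancherel's theorem in $t$, the retarded and advanced Duhamel operators of $e^{tA}\Psi$ map $wL^2H^{s-1/2}$ to $w^{-1}L^2H^{s+1/2}$.

*Step 2: smoothing.* Let $g_1=\int e^{-tA}\Psi h\,dt$. Step 1, applied to $\psi^2$ with $s=1$, gives
$$\langle Lg_1,g_1\rangle=\int\Big\langle L\int e^{(t-\tau)A}\Psi^2h(\tau)\,d\tau,\ h(t)\Big\rangle dt\lesssim\|w^{-1}h\|_{L^2H^{1/2}}^2 .$$
Duality with respect to the symplectic form yields
$$\|we^{tA}\Psi g\|_{L^2H^{s+1/2}}\lesssim\|g\|_{H^s}$$
for $s=-1$. Applying this to $Ag$ and using ellipticity gives $s=1$. The other $s$ follow by interpolation.

*Step 3: Strichartz estimates.* The function $\phi=e^{tA}\Psi g$ solves $(\partial_t-A_0)\phi=iV\phi\in wL^2H^{s+1/2}$. Split it with a smooth frequency cutoff that equals 1 near $\xi=0$ and is supported in $|\xi|^2\le\delta/2$.

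The high part lies in $L^qW^{s,r}$ by the free Strichartz and smoothing estimates and the Christ–Kiselev lemma [CK]. That lemma permits restricting a bounded integral operator $L^a_t\to L^b_t$ to $\tau<t$ when $a<b$.

The time spectrum of $\phi$ lies in $|\tau|\ge\omega+\delta$. So on the spectrum of the low part, the symbol of $\partial_t-A_0$ has modulus at least $\delta/2$. The low part therefore lies in $L^2L^2\cap L^\infty L^2$, and hence in $L^qW^{s,r}$ by Bernstein's inequality. This proves the case $h=0$.

*Step 4.* By duality, $h\mapsto\int e^{-tA}\Psi h\,dt$ maps $\mathcal F^s$ to $H^s$. Write $\Psi=\tilde\Psi\Psi$ with $\tilde\Psi$ of the same type, and compose the two estimates. The Christ–Kiselev lemma gives every inhomogeneous estimate except the one from $L^2_t$ to $L^2_t$, which was proved in Step 1. ∎

## 3. Modulation and almost conserved quantities

In Sections 3–6, $u$ is a multi-soliton and $t$ is large. We fix $c_1>0$ smaller than all the exponential rates in the error terms below. These rates depend only on the soliton parameters.

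### The decomposition

Define
$$T_kg=e^{i(v_k\cdot x/2-|v_k|^2t/4+\omega_kt+\gamma_k(t))}g(x-v_kt-y_k(t)),$$
and write
$$u=\tilde R+\varepsilon,\qquad \tilde R=\sum_kT_kQ_{\mu_k(t)},\qquad \varepsilon_k=T_k^{-1}\varepsilon,\qquad \nu=\|\varepsilon\|_{H^1}.$$
When working with soliton $k$ we often drop the index. The objects $Q,L,A,\dots$ are then taken at frequency $\mu=\mu_k$.

We impose $\langle\varepsilon_k,xQ\rangle=0$ and the following conditions:

* in the noncritical cases, $\mu_k\equiv\omega_k$ and $\langle\varepsilon_k,i\Lambda Q\rangle=0$;
* in the critical case, $\langle\varepsilon_k,i\rho\rangle=\langle\varepsilon_k,|x|^2Q\rangle=0$.

The implicit function theorem gives $C^1$ parameters with
$$\nu\to0,\qquad(\gamma_k,y_k,\mu_k)\to(\gamma_k^0,y_k^0,\omega_k). \tag{4}$$

Put
$$\beta_k=\dot\gamma_k+\omega_k-\mu_k,\qquad \mathcal D_k=-i\beta_k+\dot y_k\cdot\nabla,\qquad \mathrm{Mod}=\sum_k(|\beta_k|+|\dot y_k|+|\dot\mu_k|).$$
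Let $G_U(g)=f(U+g)-f(U)-f'(U)g$ and $G=G_Q$. Note that $G_0=f$. For bounded $U,U'$,
$$|G_U(g)|\lesssim|g|^2+|g|^p,\qquad|G_U(g)-G_{U'}(g)|\lesssim|U-U'|\,(|g|+|g|^{p-1}). \tag{5}$$
With $\mathbf A=i\Delta+i\sum_kT_kV_kT_k^{-1}$, equation (1) becomes
$$\partial_t\varepsilon=\mathbf A\varepsilon+iG_{\tilde R}(\varepsilon)+\sum_kT_k(\mathcal D_kQ-\dot\mu_k\partial_\mu Q)+O_{H^1}(e^{-c_1t}). \tag{6}$$

Introduce the coordinates
$$a_k=\langle\varepsilon_k,Q\rangle,\quad b_k=\langle\varepsilon_k,-i\nabla Q\rangle,\quad \ell_k=\langle\varepsilon_k,i\Lambda Q\rangle,\quad h_k^\pm=\langle\varepsilon_k,iY^\mp\rangle,$$
with $h_k^\pm=0$ unless $p$ is supercritical. Let $\bar n=4$ if $d\le4$ and $\bar n=3$ if $d=5$, so that $H^1\subset L^{\bar n}$. Put
$$\alpha=\sum_k(|a_k|+|b_k|+|h_k^+|+|h_k^-|),\qquad \mathfrak q=\|\varepsilon\|^2+\nu^{\bar n}+e^{-c_1t}.$$

By (5), $\|G(\varepsilon_k)\|_{L^1}\lesssim\mathfrak q$. For each of the profiles $Z$ above, (6) gives
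$$\tfrac d{dt}\langle\varepsilon_k,Z\rangle=\langle\varepsilon_k,L(iZ)\rangle+\langle\mathcal DQ-\dot\mu\,\partial_\mu Q,Z\rangle+O(\mathfrak q+\mathrm{Mod}\,\|\varepsilon\|).$$
The orthogonality conditions first imply $\mathrm{Mod}\lesssim\|\varepsilon\|+\mathfrak q$. We then obtain
$$M(Q)\dot y=2b+O(\mathfrak q),\qquad \tfrac d{dt}(\ell+\kappa\gamma)=2\mu a+O(\mathfrak q), \tag{7}$$
$$|\dot a|+|\dot b|\lesssim\mathfrak q,\qquad \dot h^\pm=\pm eh^\pm+O(\mathfrak q). \tag{8}$$
In the critical case we also have, with $c_*=8/\|xQ_1\|^2$,
$$\beta=O(\mathfrak q),\qquad\dot\mu=c_*\mu^2\ell+O(\mathfrak q). \tag{9}$$
In all cases $|\beta|+|\dot y|\lesssim\alpha+\mathfrak q$.

The usual local Strichartz argument, applied to (6), gives for every admissible pair and every $2\le j\le2p$
$$\|\varepsilon\|_{L^q([t,t+1];W^{1,r})}+\|\varepsilon\|_{L^j([t,t+1]\times\mathbb R^d)}\lesssim\sup_{[t,t+1]}\nu+e^{-c_1t}. \tag{10}$$

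### Localization

Let $v_*=\frac1{10}\min_{j\ne k}|v_j-v_k|$. Let $\chi=\chi_0(x/t)$ be a smooth cutoff with values in $[0,1]$, equal to 1 for $|x|\le v_*t$ and to 0 for $|x|\ge2v_*t$. Let $\Omega$ be the annulus in between, and put $z_k=\chi\varepsilon_k$. The functions $T_kz_k$ have disjoint supports. By (5), (6) and (10),
$$\partial_tz=Az+i\chi G(\varepsilon_k)+\mathcal D(Q+z)-\dot\mu\,\partial_\mu Q+S+\mathcal E, \tag{11}$$
where
$$S=(\partial_t\chi-\dot y\cdot\nabla\chi-i\Delta\chi)\varepsilon_k-2i\nabla\chi\cdot\nabla\varepsilon_k .$$
The term $S$ is supported in $\Omega$, and $\|S\|_{H^s}\lesssim t^{-1}\|\varepsilon\|_{H^{s+1}}$ for $-1\le s\le0$. The error $\mathcal E$ is $O(e^{-c_1t})$ both in $H^{-1}$ and in $L^2([t,t+1]\times\mathbb R^d)$.

As in [MMT], consider the local mass and momentum
$$m_k=M(Q+z_k)-M(Q),\qquad\pi_k=\mathsf P(Q+z_k).$$
Up to $O(e^{-c_1t})$, these equal $a_k+M(z_k)$ and $b_k+\mathsf P(z_k)$.

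By (11), $Q+z$ solves the NLS with additional phase and translation generators and with forcing $i(\chi G(\varepsilon_k)-G(z))+S+\mathcal E$. Up to an error like $\mathcal E$,
$$\chi G(\varepsilon_k)-G(z)=(\chi-\chi^p)f(\varepsilon_k). \tag{12}$$
This term does not contribute to $\dot m$. After an integration by parts, it contributes $O(\nu^{p+1}/t)$ to $\dot\pi$. Thus
$$\dot m=\langle z,S\rangle+\mathfrak e,\qquad\dot\pi=\langle-i\nabla z,S\rangle+O(\nu^3/t)+\mathfrak e, \tag{13}$$
where $\mathfrak e$ denotes any function with $\int_t^{t+1}|\mathfrak e|\lesssim e^{-c_1t}$. Momentum identities at $H^1$ regularity are justified by mollification, since the forcing lies in $L^1_{\rm loc}L^2$. In particular $|\dot m|+|\dot\pi|\lesssim\nu^2/t+|\mathfrak e|$.

The mass and energy of $u$ equal the sums of those of the $R_k$. In the critical case $M(Q_\mu)$ and $E(Q_\mu)$ do not depend on $\mu$. Also $E(T_kg)=E(g)+v_k\cdot\mathsf P(g)+\frac14|v_k|^2M(g)$. Expanding around $\tilde R$ therefore gives
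$$2\sum a_k+\|\varepsilon\|^2=O(e^{-c_1t}), \tag{14}$$
$$\sum\Big[\big(\tfrac14|v_k|^2-\mu_k\big)a_k+v_k\cdot b_k\Big]+\tfrac12\|\nabla\varepsilon\|^2-\tfrac12\sum\langle V_k\varepsilon_k,\varepsilon_k\rangle=O(\nu^3+e^{-c_1t}). \tag{15}$$

### The particle number

Define
$$\mathbf B=I+\sum_kT_kK_kT_k^{-1},\qquad\mathcal N(g)=\langle\mathbf Bg,g\rangle .$$
By Lemma 1 and the symmetry of $K$, with $g_k=T_k^{-1}g$,
$$\mathcal N(g)=\sum_k\langle B_k\chi g_k,\chi g_k\rangle+\Big(\|g\|^2-\sum_k\|\chi g_k\|^2\Big)+O(e^{-c_1t})\|g\|^2. \tag{16}$$
Hence $\|g\|^2\le C\mathcal N(g)+C\sum\|(I-P_k)g_k\|^2$. Also $\mathbf BT_kZ=O(e^{-c_1t})$ for $Z\in X_0$.

If $\partial_tg=\mathbf Ag+h$, then
$$\tfrac d{dt}\mathcal N(g)=2\langle\mathbf Bg,h\rangle+O(\mathrm{Mod}+e^{-c_1t})\|g\|^2. \tag{17}$$
Indeed, the $k$-th potential contributes $2\langle g_k,iVg_k\rangle$ to the derivative of $\|g\|^2$. This cancels $2\langle Kg_k,Ag_k\rangle$, because $\langle Bg_k,Ag_k\rangle=0$. Terms involving two different solitons are exponentially small. Finally, $\langle Kg_k,\mathcal Dg_k\rangle$ and $\dot\mu\langle\partial_\mu Kg_k,g_k\rangle$ are $O(\mathrm{Mod})\|g\|^2$ by Lemma 1, since $K_\mu$ is conjugate to $K_1$ by a unitary dilation.

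## 4. A first rate of convergence

**Lemma 3.** *There are $W_k=O(\|\varepsilon\|^2)$ such that*
$$\Theta=\sum_k\mu_k^{-1}\big(\ell_k+\kappa_k\gamma_k-\tfrac12W_k\big)$$
*satisfies*
$$\dot\Theta\le-c\|\varepsilon\|^2+C(\alpha^2+\nu^{\bar n}+e^{-c_1t}). \tag{18}$$

The correction $W_k$ is a smoothed local virial, in the spirit of [MR]. We need only the coercivity (3).

*Proof.* Let $\delta>0$ be small. Choose a logarithmic cutoff $\zeta\in C_c^\infty$ with $0\le\zeta\le1$ such that, with $X=\zeta^2x$,
$$\zeta=1\ \text{ for }|x|\le1/\delta,\qquad\langle x\rangle|\nabla\zeta|\le\delta^3,\qquad|\Delta\operatorname{div}X|\le\delta .$$
Put
$$\Gamma=X\cdot\nabla+\tfrac12\operatorname{div}X,\qquad J=(1-\delta^2\Delta)^{-1/2},\qquad g=Jz,\qquad W=\langle-i\Gamma g,g\rangle .$$
Then $\|g\|\le\|z\|$, $\|\nabla g\|\le\|z\|/\delta$, and $J\Gamma J$ maps $L^2$ to $H^1$. Write $\approx$ for equality, at large times, up to
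$$C\delta\big(\|\zeta g\|_{H^1}^2+\|\varepsilon\|^2\big)+C_\delta\big(\alpha^2+\nu^{\bar n}+e^{-c_1t}\big),$$
where $C$ is independent of $\delta$.

*The phase.* Since $p>2$,
$$|G(\varepsilon_k)-\tfrac12f''(Q)(\varepsilon_k,\varepsilon_k)|\le\delta|\varepsilon_k|^2+C_\delta|\varepsilon_k|^{\max(p,\bar n)}.$$
Moreover $\frac12f''(Q)\Lambda Q=U$, where $U=V+\frac12x\cdot\nabla V$. Keeping the quadratic terms in (7) gives
$$\tfrac d{dt}(\ell+\kappa\gamma)\approx2\mu a+\langle Uz,z\rangle+\dot\mu\langle z,i\Lambda\partial_\mu Q\rangle. \tag{19}$$

*The virial.* In (11), the terms $i\chi G$, $\mathcal D(Q+z)$, $S$ and $\mathcal E$ have $H^{-1}$ norm $\lesssim\nu^2+\alpha+\|\varepsilon\|/t+e^{-c_1t}$. Their contribution to $\dot W$ is therefore $\approx0$. The remaining terms give
$$\begin{aligned}-\tfrac12\dot W\approx{}&-\sum_{j,l}\langle(\partial_jX_l)\partial_jg,\partial_lg\rangle+\tfrac14\langle(\Delta\operatorname{div}X)g,g\rangle-\tfrac12\langle(X\cdot\nabla V)g,g\rangle\\&+\langle\Gamma g,[J,V]z\rangle-\dot\mu\langle z,iJ\Gamma J\partial_\mu Q\rangle .\end{aligned} \tag{20}$$
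By the choice of $\zeta$, the first line is $\approx-\|\nabla(\zeta g)\|^2-\frac12\langle(x\cdot\nabla V)g,g\rangle$. There are three further estimates.

* The terms with $\dot\mu$ occur only in the critical case. There $\Lambda=d/2+x\cdot\nabla$, so $\|(\Lambda-J\Gamma J)\partial_\mu Q\|\lesssim\delta$. Their sum in (19) and (20) is $\approx0$.
* The kernel of $J$ is integrable and decays exponentially at scale $\delta$. Schur's test gives $\|\langle x\rangle[J,V]\|_{L^2\to L^2}\lesssim\delta$. Since $|\Gamma g|\lesssim\langle x\rangle(\zeta|\nabla g|+|g|)$, the commutator term is $\approx0$.
* We have $z-g=\delta\,\mathbf n(-i\delta\nabla)\cdot\nabla g$, where $\mathbf n(\xi)=-i\xi/(1+\langle\xi\rangle)$ is bounded and Lipschitz. Thus $[U,\mathbf n(-i\delta\nabla)]=O(\delta)$ on $L^2$, and
$$\|U(z-g)\|\lesssim\delta\|U\nabla g\|+\delta^2\|\nabla g\|\lesssim\delta(\|\zeta g\|_{H^1}+\|z\|).$$
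Hence $\langle Uz,z\rangle\approx\langle Ug,g\rangle$.

Adding (19) and (20), we find
$$\tfrac d{dt}\big(\ell+\kappa\gamma-\tfrac12W\big)\approx2\mu a-\langle L\zeta g,\zeta g\rangle+\mu\|\zeta g\|^2 .$$
For $Z\in\mathcal Z$ we have $|\langle\zeta g,Z\rangle|\lesssim\alpha+\delta\|\varepsilon\|+e^{-c_1t}$. Apply (3) and use $\|\zeta g\|\le\|z\|$. For some $c\in(0,1)$ independent of $\delta$,
$$\mu^{-1}\tfrac d{dt}\big(\ell+\kappa\gamma-\tfrac12W\big)\le2a+(1-c)\|z\|^2+C\delta\|\varepsilon\|^2+C_\delta(\alpha^2+\nu^{\bar n}+e^{-c_1t}).$$
In the critical case, differentiating $\mu^{-1}$ adds $-c_*\ell^2+o(\mathfrak q)$ by (9), and the first term has the favourable sign. Now sum over $k$, use $\sum\|z_k\|^2\le\|\varepsilon\|^2$ and (14), and fix $\delta$ small. ∎

**Proposition 4.** *We have $\int^\infty\big(\nu^2+\sum_k(|a_k|+|b_k|)\big)dt<\infty$.*

*Proof.* Let $I=\int_T^{T'}\nu^2$. All integrals in this proof are over $[T,T']$. The constants do not depend on $T$ or $T'$, and $o(1)$ refers to $T\to\infty$.

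By (4) and (7), $|\int a|+|\int b|\lesssim1+I$. For $a$, we use that the derivative of $(\ell+\kappa\gamma)/\mu$ is $2a+O(\mathfrak q)$. Hence $|\int m|\lesssim1+I$. By (13),
$$\int|m|\le\Big|\int m\Big|+2\int|m(t)-m(T')|\,dt\le\Big|\int m\Big|+2\int t|\dot m|\,dt\lesssim1+I .$$
The same holds for $\pi$. Therefore
$$\int(|a|+|b|)\lesssim1+I. \tag{21}$$
By (8),
$$\tfrac d{dt}\big(|h^+|^2-|h^-|^2\big)=2e\big(|h^+|^2+|h^-|^2\big)+O(\nu\mathfrak q).$$
Together with (21), this gives $\int\alpha^2\lesssim1+o(1)I$.

By (4), $\Theta$ is bounded. So (18) gives $\int\mathfrak q\lesssim1+o(1)I$. By (7), the linear terms in (15) are derivatives of bounded functions, up to $O(\mathfrak q)$. Integrating (15) thus gives $\int\|\nabla\varepsilon\|^2\lesssim1+o(1)I$.

We conclude that $I\lesssim1+o(1)I$. Fix $T$ large, let $T'\to\infty$, and use (21). ∎

The next two sections prove the following improvement.

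**Proposition 5.** *For every $n$, $\|u(t)-R(t)\|_{H^1}=O(t^{-n})$.*

It suffices to prove this for $\nu$, because (7) and (9) can then be integrated from infinity.

## 5. Proof of Proposition 5 in the noncritical cases

### A pointwise bound

Substitute $a=m-M(z)$ and $b=\pi-\mathsf P(z)$ in (14) and (15). With $\mathfrak m=\sum(|m_k|+|\pi_k|)$, we obtain
$$\|\varepsilon\|^2-\sum\|z_k\|^2=O(\mathfrak m+e^{-c_1t}),$$
$$\sum\langle L_kz_k,z_k\rangle+\Big(\|\nabla\varepsilon\|^2-\sum\|\nabla T_kz_k\|^2\Big)=O(\mathfrak m+\nu^3+e^{-c_1t}).$$
The expression in parentheses is at least $-C\nu^2/t$. So (3) implies
$$\nu^2\lesssim\mathfrak m+\sum_{k,\pm}|h_k^\pm|^2+e^{-c_1t}. \tag{22}$$
By (13) and (8),
$$\mathfrak m(t)\lesssim\int_t^\infty\frac{\nu^2}s\,ds+e^{-c_1t},\qquad|h^\pm(t)|\lesssim\sup_{s\ge t/2}\nu(s)^2+e^{-c_1t}. \tag{23}$$
Proposition 4 gives $\mathfrak m=o(1/t)$. Thus $d_0(t)=t\sup_{s\ge t}\nu(s)^2$ satisfies $d_0(t)\le o(1)+o(1)d_0(t/2)$, and so tends to zero. Consequently
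$$D(T):=\sup_{t\ge T}t\,\nu(t)^2\to0 .$$

Define $\eta=\eta_T$ by
$$\eta^2=D(T/2)/T+e^{-c_1T/2}.$$
We work on $[T,2T]$, and $o(\cdot)$ refers to $T\to\infty$. On this interval, (23) gives
$$\nu\lesssim\eta,\qquad\alpha+\mathrm{Mod}+\|(I-P)z\|\lesssim\eta^2,\qquad T\eta^2=o(1). \tag{24}$$
Our goal is to show $\nu=o(\eta)$.

### The radiation

Fix a small $\delta>0$. Take $\Psi$ as in Lemma 2, with $0\le\psi\le1$ and $\psi=1$ on $[\omega+2\delta,\infty)$. Put
$$\Pi=P-\Psi=(1-\psi(|A|))(P-E_*)+E_* .$$
This is a compactly supported function of $|A|$ with values in $[0,1]$. It therefore maps every $H^s$ into every $H^{s'}$. Decompose
$$z=\sigma+\phi+(I-P)z,\qquad\sigma=\Pi z,\qquad\phi=\Psi z .$$

By (2), we can choose an admissible pair with
$$q>2,\qquad r\ge p+1,\qquad 1/q\ge(3-p)/2 .$$
Indeed, $1/q$ can approach $1/2$ if $d\ge2$, and $1/4$ if $d=1$. Then $2\le pr'\le p+1$, and $T^{1/q'}\eta^{p-1}\le(T\eta^2)^{(p-1)/2}=o(1)$.

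Split $\chi G(\varepsilon_k)=G^1+G^2$, where $G^2=\chi f(\varepsilon_k)$. We claim that, on $[T,2T]$,
$$\|G(\varepsilon_k)\|_{L^2L^2}+\|w^{-1}G^1\|_{L^2H^{1/2}}\lesssim T^{1/2}\eta^2=o(\eta), \tag{25}$$
$$\|f(\varepsilon_k)\|_{L^{q'}W^{1,r'}}\lesssim T^{1/q'}\eta^p=o(\eta). \tag{26}$$
It suffices to work on unit intervals and use (10). The bound on $G$ follows from (5). For (26), put every factor in $L^{pr'}_x$.

For $G^1$, treating $|\varepsilon_k|\le Q/2$ and $|\varepsilon_k|>Q/2$ separately gives
$$|G^1|+|\nabla G^1|\lesssim Q^\theta\big(|\varepsilon_k|+|\varepsilon_k|^{\tilde p-1}\big)\big(|\varepsilon_k|+|\nabla\varepsilon_k|\big),\qquad\tilde p=\max(2,p-1).$$
If $d=1$, this bounds $w^{-1}G^1$ in $H^1$. If $d\ge2$, we use $W^{1,2d/(d+1)}\subset H^{1/2}$. For $d=2$, Sobolev embedding then suffices. For $3\le d\le5$, use $\varepsilon\in L^\infty L^{2d/(d-2)}\cap L^2W^{1,2d/(d-2)}$, the spare decay of $Q^\theta/w$, and $\tilde p\le(d+1)/(d-2)$. This proves the claim.

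Let $\tilde S=S+\mathcal Dz+\mathcal E$. Then $\|S\|_{L^1L^2}\lesssim\eta$ and $\|\tilde S-S\|_{L^1L^2}=o(\eta)$. Write $\phi=\phi_1+\phi_2$, where
$$\phi_2(t)=\int_T^te^{(t-s)A}\Psi\,i\chi G(\varepsilon_k)\,ds,\qquad\partial_t\phi_1=A\phi_1+\Psi\tilde S .$$
Put $\eta_0=\sup_{[T,2T]}\|\varepsilon\|$. Lemma 2 with $s=1$, $0$ and $-\frac12$ gives
$$\|\phi_2\|_{\mathcal Y^1}=o(\eta),\qquad\|\phi\|_{\mathcal Y^0}\lesssim_\delta\eta,\qquad\|w\phi_1\|_{L^2L^2}^2\lesssim_\delta\eta_0\eta+o(\eta^2). \tag{27}$$

We also need
$$\|\mathbf 1_\Omega\,\varepsilon_k\|_{L^qL^r}\lesssim\eta. \tag{28}$$
To see this, multiply $\varepsilon_k$ by a cutoff $\tilde\chi(x/t)$ that equals 1 on $\Omega$ and is supported in $v_*t/2\le|x|\le3v_*t$. The product solves the free equation with source $i\tilde\chi f(\varepsilon_k)+O_{L^1L^2}(\eta)$. Now apply (26) and the free Strichartz estimate.

### The $L^2$ norm is $o(\eta)$

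Define the symmetric operator
$$C=(L/\omega-B)\Pi=B(|A|/\omega-1)\Pi$$
and the corrected particle number
$$\mathcal N_\delta=\mathcal N(\varepsilon)+\sum_k\langle C_kz_k,z_k\rangle .$$
Since $|A|\ge c$, we have $B+C=B(1-\Pi+\Pi|A|/\omega)\ge cB$, with $c$ independent of $\delta$. By (16) and (24),
$$\mathcal N_\delta\ge c\|\varepsilon\|^2-O(\eta^4). \tag{29}$$

We have $\langle Cz,Az\rangle=0$ and $CX_0=0$. The spectral part of $C$ in $[\omega-\delta,\omega+2\delta]$ has norm $O(\delta)$ on $L^2$. The rest has finite rank. Since $S$ is supported in $|x|\ge v_*T$, it follows that
$$\int_T^{2T}|\langle Cz,S\rangle|\,dt\le(O(\delta)+o(1))\eta^2 .$$

Pointwise, $\operatorname{Re}(\bar\varepsilon\,if(\varepsilon))=0$. So (5) and Lemma 1 give
$$\langle\mathbf B\varepsilon,iG_{\tilde R}(\varepsilon)\rangle=\sum_k\langle B_kz_k,i\chi G(\varepsilon_k)\rangle+O(e^{-c_1t}).$$
Also $(B+C)z=B\phi+L\sigma/\omega$. From (11) and (17), we conclude that
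$$\dot{\mathcal N}_\delta=2\sum_k\Big[\langle B\phi,i\chi G(\varepsilon_k)\rangle+\omega_k^{-1}\langle A\sigma,\chi G(\varepsilon_k)\rangle\Big], \tag{30}$$
up to an error of size $(O(\delta)+o(1))\eta^2$ in $L^1(T,2T)$.

For the first term, write $B\phi=\phi+K\phi$. By symmetry of $K$, $\|K\phi\|\lesssim\|w\phi\|$. So (25)–(27) show that this term is $o(\eta^2)$ in $L^1$.

In the second term we may replace $\chi G(\varepsilon_k)$ by $G(\sigma)$. Indeed, up to an error like $\mathcal E$, (12) gives
$$|\chi G(\varepsilon_k)-G(\sigma)|\lesssim\mathbf 1_\Omega|\varepsilon_k|^p+\big(w^2(|z|+|\sigma|)+|z|^{p-1}+|\sigma|^{p-1}\big)\,|\phi+(I-P)z| .$$
Moreover $\|A\sigma\|_{L^2\cap L^\infty}\lesssim_\delta\eta$. By Hölder's inequality, (24), (27) and (28), the replacement costs
$$O_\delta\big(T^{1/2}\eta^3+T^{1/q'}\eta^{p+1}+T\eta^4\big)=o(\eta^2).$$

What remains is almost a time derivative. Let
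$$\mathcal C(\sigma)=\int\big[F(Q+\sigma)-F(Q)\big]-\langle f(Q),\sigma\rangle-\tfrac12\langle V\sigma,\sigma\rangle=O_\delta(\eta^3).$$
Since $\partial_t\sigma=A\sigma+\Pi(i\chi G(\varepsilon_k)+\tilde S)$,
$$\langle A\sigma,G(\sigma)\rangle=\tfrac d{dt}\mathcal C(\sigma)-\big\langle G(\sigma),\Pi(i\chi G(\varepsilon_k)+\tilde S)\big\rangle .$$
As $\|G(\sigma)\|\lesssim_\delta\eta^2$, the integral of this over any subinterval of $[T,2T]$ is $O_\delta(\eta^3+T\eta^4)=o(\eta^2)$.

We have shown that
$$|\mathcal N_\delta(2T)-\mathcal N_\delta(T)|\le(O(\delta)+o(1))\eta_T^2 .$$
Now $\eta_{2^jT}^2\le2^{-j}\eta_T^2$ and $\mathcal N_\delta(t)\to0$. Summing over dyadic intervals and using (29), we get $\limsup_{T\to\infty}\|\varepsilon(T)\|^2/\eta_T^2\lesssim\delta$. Since $\delta$ is arbitrary,
$$\eta_0=o(\eta). \tag{31}$$

### The $H^1$ norm is $o(\eta)$

Now fix $\delta$. By (13) and (31), $m(2T)-m(T)=o(\eta^2)$.

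For the momentum, note that $I-\Psi$ maps $L^2$ to $H^1$. Hence
$$\langle-i\nabla z,\tilde S\rangle=\langle-i\nabla\phi,\Psi\tilde S\rangle+O(\eta_0\|\tilde S\|).$$
By (13), (27) and (31),
$$\pi(2T)-\pi(T)=\int_T^{2T}\langle-i\nabla\phi_1,\Psi\tilde S\rangle\,dt+o(\eta^2).$$
The equation for $\phi_1$ gives
$$\langle-i\nabla\phi_1,\Psi\tilde S\rangle=\tfrac d{dt}\mathsf P(\phi_1)-\tfrac12\langle(\nabla V)\phi_1,\phi_1\rangle .$$
Since $\phi_1=\Psi z-\phi_2$, we have $\|\phi_1\|=o(\eta)$ and $\|\phi_1\|_{H^1}\lesssim\eta$. So $\mathsf P(\phi_1)=o(\eta^2)$. The last term integrates to $o(\eta^2)$ by (27) and (31).

Summing dyadically gives $\mathfrak m(T)=o(\eta_T^2)$. By (22) and (24), $\nu(T)^2=o(\eta_T^2)$. It follows that
$$D(T)\le o(1)\,D(T/2)+O(e^{-c_1T/4}).$$
Iterating, $D(T)=O(T^{-n})$ for every $n$. ∎

## 6. Proof of Proposition 5 in the critical case

Here $d\le3$, $\bar n=4$ and $\kappa=0$. Let $\mathcal J(t)=\int_t^\infty\mathfrak q$, which is finite by Proposition 4. By (8), $\alpha\lesssim\mathcal J$. By (14) and (15), also $\nu^2\lesssim\mathcal J$. Proposition 4 then gives
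$$\int_t^\infty(\alpha^2+\nu^4)=o(\mathcal J(t)). \tag{32}$$
Since $\Theta\to0$, integrating (18) yields $\Theta\ge c\mathcal J-Ce^{-c_1t}$.

*Convergence of the frequencies gains one integration.* Put $\Xi=\sum(\mu_k^{-2}-\omega_k^{-2})$. By (9),
$$\dot\Xi=-2c_*\Theta+O(\mathfrak q)\le-c\mathcal J+C\mathfrak q .$$
Since $\Xi\to0$, the function $\mathcal J_1(t)=\int_t^\infty\mathcal J$ is finite, and
$$c\mathcal J_1\le\Xi+C\mathcal J. \tag{33}$$

*Convergence of the phases gains another.* Let $\lambda_k=\mu_k-\omega_k$. By (9), $\lambda_k=\dot\gamma_k+O(\mathfrak q)$, so $\int_T^{T'}\lambda_k=O(1)$. By (7) and (9), $|\dot\mu_k|\lesssim\mathcal J_1+\mathcal J+\mathfrak q$. Integrating by parts,
$$\int_T^{T'}\lambda_k^2=O(1)-\int_T^{T'}(\gamma_k-\gamma_k^0)\dot\mu_k\le C+o(1)\int_T^{T'}\mathcal J_1 .$$
Now $\Xi=-2\sum\omega_k^{-3}\lambda_k+O(\sum\lambda_k^2)$. Integrating (33) with $T$ large therefore gives $\int^\infty\mathcal J_1<\infty$, that is, $\int^\infty t\mathcal J\,dt<\infty$. Since $\mathcal J$ decreases, $\mathcal J=o(t^{-2})$. Hence
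$$\nu=o(1/t).$$

*Conclusion.* Put $D_1(T)=\sup_{t\ge T}t\|\varepsilon(t)\|$, which tends to zero. By (5), (6) and (17),
$$\Big|\tfrac d{dt}\mathcal N(\varepsilon)\Big|\lesssim\big(\nu+\|\varepsilon\|_\infty+\|\varepsilon\|_\infty^{p-1}\big)\|\varepsilon\|^2+e^{-c_1t}.$$
The coefficient in parentheses has integral $o(1)$ over $[T,2T]$. For $d=1$ this follows from Sobolev embedding. For $d=2,3$ it follows from (10) with $r=4$. Thus
$$|\mathcal N(\varepsilon(t))|\le o(1)D_1(t)^2t^{-2}+Ce^{-c_1t}.$$

We estimate the remaining coordinates, each up to $O(e^{-c_1t})$:

* By (32), $\alpha\lesssim\mathcal J\lesssim D_1^2/t=o(D_1/t)$.
* By (13), $|a|\lesssim\|\varepsilon\|^2+\int_t^\infty\|\varepsilon\|\,\nu\,ds/s=o(D_1/t^2)$.
* By (7), $|\ell|\lesssim\int_t^\infty|a|+\mathcal J=o(D_1/t)$.

Since $\|(I-P)\varepsilon_k\|\lesssim\alpha+|\ell_k|$, (16) gives
$$D_1(T)\le o(1)D_1(T)+Ce^{-c_1T/4}.$$
So $\|\varepsilon\|$ decays exponentially. Then so do $\mathcal J$ and $\nu$. ∎

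## 7. The stable manifold at infinity: proof of the theorem

From now on $T_k$ has the fixed parameters $\gamma_k^0,y_k^0$, and $\mu_k=\omega_k$. Thus (16) and (17) hold with $\mathrm{Mod}=0$. The function $R+g$ solves (1) if and only if
$$\partial_tg=\mathbf Ag+\mathcal G(g),\qquad\mathcal G(g)=i\Big[f(R+g)-\sum f(R_k)-\sum f'(R_k)g\Big]. \tag{34}$$

In the supercritical case put $\mathbf Y_k=T_kY_k^-$ and $\mathbf h_k(g)=\langle T_k^{-1}g,iY_k^+\rangle$. In the other cases, omit all terms containing these objects. We have $\mathbf h_k(\mathbf Y_j)=\delta_{jk}+O(e^{-c_1t})$. If $\partial_tg=\mathbf Ag+h$, then
$$\tfrac d{dt}\mathbf h_k(g)=-e_k\mathbf h_k(g)+\mathbf h_k(h)+\mathbf r_k(g), \tag{35}$$
where $\mathbf r_k$ is a linear functional on $L^2$ of norm $O(e^{-c_1t})$.

### The backward flow

Let $\mathbf U(t,s)$ be the propagator of $\mathbf A+\sum e_k\mathbf Y_k\mathbf h_k$. The added term moves each eigenvalue $-e_k$ to zero. We claim that
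$$\|\mathbf U(t,s)\|_{H^1\to H^1}\lesssim s^4\qquad(T_0\le t\le s). \tag{36}$$

Let $g(t)=\mathbf U(t,s)g(s)$. The component $(I-P_k)T_k^{-1}g$ solves a linear system with constant coefficients, up to an error $O(e^{-c_1t})\|g\|$. The eigenvalues of this system are nonnegative, and its Jordan blocks have size at most four. By (17), $\frac d{dt}\mathcal N(g)=O(e^{-c_1t})\|g\|^2$. So (16) yields
$$\sup_{[T_0,s]}\|g\|\lesssim s^3\|g(s)\|+e^{-c_1T_0/2}\sup_{[T_0,s]}\|g\| .$$
For large $T_0$ this gives $\|g(t)\|\lesssim s^3\|g(s)\|$. Finally,
$$\tfrac d{dt}\Big(\|\nabla g\|^2-\sum\langle f'(R_k)g,g\rangle\Big)=O(\|g\|^2).$$
Integrating proves (36).

### The fixed point

Let $\|g\|_t$ be the norm of $C H^1\cap L^{q_0}W^{1,p+1}$ on $[t,t+1]$, where $(q_0,p+1)$ is admissible. Let $\|\cdot\|_t'$ be the norm of $L^1H^1+L^{q_0'}W^{1,(p+1)'}$ on the same interval. Since $f''$ is locally $\theta$-Hölder, the inequalities of Hölder and Sobolev give, for small $g,\tilde g$,
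$$\|\mathcal G(0)\|_t'\lesssim e^{-c_1t},\qquad\|\mathcal G(g)-\mathcal G(\tilde g)\|_t'\lesssim\big(e^{-c_1t}+\|g\|_t^\theta+\|\tilde g\|_t^\theta\big)\|g-\tilde g\|_t. \tag{37}$$

Fix $n\ge7/\theta$. For large $T$, let $\mathcal B_T$ be the closed unit ball for the norm $\sup_{t\ge T}t^n\|g\|_t$. Given $|H|\le T^{-n-7}$ and $g\in\mathcal B_T$, define
$$\varphi_k(t)=e^{-e_k(t-T)}H_k+\int_T^te^{-e_k(t-s)}\big[\mathbf h_k(\mathcal G(g))+\mathbf r_k(g)\big]ds,$$
$$\Phi(g)(t)=-\int_t^\infty\mathbf U(t,s)\Big[\mathcal G(g)-\sum e_k\varphi_k\mathbf Y_k\Big]ds .$$

By (37), $\|\mathcal G(g)\|_t'+|\varphi(t)|\lesssim t^{-n-7}$. Strichartz estimates on unit intervals and (36) give $\|\Phi(g)\|_t\lesssim t^{-n-2}$. The same computation for differences gives a Lipschitz constant $O(T^{-2})$. So for large $T$, the map $\Phi$ has a unique fixed point $g_{T,H}\in\mathcal B_T$, and it is Lipschitz in $H$.

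For a small fixed $c>0$, the same estimates hold with $t^{-n}$ replaced by the smaller weight $T^{-n}e^{-c(t-T)}$. The corresponding closed subset of $\mathcal B_T$ is therefore invariant. Hence $g_{T,H}$ decays like $e^{-ct}$.

*Fixed points are solutions.* A fixed point satisfies
$$\partial_tg=\mathbf Ag+\mathcal G(g)+\sum e_k\xi_k\mathbf Y_k,\qquad\xi_k=\mathbf h_k(g)-\varphi_k .$$
By (35), $|\dot\xi|\lesssim e^{-c_1t}|\xi|$. Since $\xi\to0$, Gronwall's inequality forces $\xi=0$. So $u_{T,H}=R+g_{T,H}$ is a multi-soliton. Moreover $\mathbf h_k(g_{T,H}(T))=H_k$, so $H\mapsto u_{T,H}(T)$ has a Lipschitz inverse.

*Every multi-soliton is a fixed point.* Let $u$ be any multi-soliton and $g=u-R$. By Proposition 5 and the local Strichartz estimates, $\|g\|_t$ decays faster than any power of $t$. So for all large $T$ we have $g\in\mathcal B_T$, and $H_k:=\mathbf h_k(g(T))$ satisfies $|H|\le T^{-n-7}$. By (35), $\varphi_k=\mathbf h_k(g)$. By (36), $\mathbf U(t,s)g(s)\to0$ as $s\to\infty$. Duhamel's formula for (34) now gives $g=\Phi(g)$, that is, $u=u_{T,H}$.

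This proves parts 1 and 3. When $p\le1+4/d$ there is no parameter $H$, so any two multi-solitons coincide with the same fixed point for large $T$. This proves part 2. ∎
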